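# Dubrovin's universality conjecture without integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dubrovin conjectured that, near a generic gradient catastrophe, solutions of a weakly dispersive Hamiltonian equation are described by the tritronquée solution of the $\mathrm P_{\mathrm I}^2$ equation, with error $O(\epsilon^{4/7})$. This was known for the KdV equation and its hierarchy with special analytic data. We prove it for smooth data and every scalar Hamiltonian perturbation whose highest-order coefficient does not vanish. We also prove it for a class of Hamiltonian systems of any size, including defocusing Schrödinger equations with general nonlinearity, and for the Fermi–Pasta–Ulam–Tsingou chain.

## 1. Introduction and results

### 1.1 The problem and previous work

Let $U(X,T)$ be the real pole-free (tritronquée) solution of the $\mathrm P_{\mathrm I}^2$ equation
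$$X=TU-\Big[\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}\Big],\tag{1}$$
constructed by Claeys and Vanlessen [CV]. It appeared in the theory of wave breaking through the work of Gurevich–Pitaevskii [GP] and Suleimanov [Su].

Dubrovin [Du, Main Conjecture, Part 3] conjectured that $U$ describes the birth of a dispersive shock for every generic Hamiltonian perturbation of a scalar hyperbolic equation, integrable or not. Dubrovin, Grava, Klein and Moro [DGKM] formulated the conjecture for two-component systems. Existence of the perturbed solution slightly beyond the breaking time is part of both conjectures.

The best previous results are these.

* Claeys and Grava proved the conjecture for KdV [CG1] and its hierarchy [CG2]. They use inverse scattering and require analytic, decaying data with a single negative hump.
* For non-integrable equations, the small dispersion limit has been justified on time intervals ending before the catastrophe. See Masoero–Raimondo [MR] for generalized KdV and Grenier [Gr] for defocusing Schrödinger equations. At the catastrophe, the evidence is formal and numerical [DGK, DGKM].
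* The viscous analogue, which has a different profile, was treated by Il'in [Il], Chaturvedi–Graham [ChG] and Anderson–Chaturvedi–Graham [ACG].

To my knowledge, no non-integrable case of the conjecture has been proved before.

### 1.2 Setting

Let $x\in\mathbb X$, where $\mathbb X$ is the line or a circle, and let $u$ take values in an open set $\Omega\subset\mathbb R^n$. Consider
$$\mathcal R(u):=u_t+A(u)u_x+\mathcal P(u)=0,\qquad \mathcal P=\sum_{k\ge2}\epsilon^kP_k,\qquad u|_{t=0}=u_0.\tag{2}$$
The sum is finite. Each $P_k$ is a polynomial in $u_x,u_{xx},\dots$ with coefficients smooth in $u$, homogeneous of degree $k+1$ when $\deg\partial_x^ju=j$. Let $B(u)$ be the matrix coefficient of $u_{xxx}$ in $P_2$, and $\tilde B(u)$ that of $u_{xxxx}$ in $P_3$.

We assume that $A$ is smooth and has distinct real eigenvalues $\lambda_1,\dots,\lambda_n$, in any order, with smooth eigenvectors $r_i$. Let $v$ solve $v_t+A(v)v_x=0$ with the same $\epsilon$-independent data $u_0$.

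**Definition.** The solution $v$ has a *generic catastrophe* at $(x_c,t_c)$, $t_c>0$, if the following two conditions hold.

1. It is continuous on $\mathbb X\times[0,t_c]$, takes values in a compact subset of $\Omega$, and is smooth except at $(x_c,t_c)$. Outside any neighbourhood of that point, each $\partial_x^jv$, $j\ge1$, is bounded in $L^2_x\cap L^\infty_x$ uniformly in $t$.
2. There are functions $\varphi(\sigma,t)$ and $\hat v(\sigma,t)$, smooth near $(0,t_c)$ up to $t=t_c$, with $v(\varphi,t)=\hat v$ and $\varphi_t=\lambda_1(\hat v)$. At $(0,t_c)$ they satisfy
$$\varphi=x_c,\qquad\varphi_\sigma=\varphi_{\sigma\sigma}=0,\qquad\varphi_{\sigma t}<0<\varphi_{\sigma\sigma\sigma}.$$

This is the usual cusp singularity [Al, DGKM, ACG]. For $n=1$ it occurs whenever $u_0'\in H^\infty$, the range of $u_0$ is relatively compact in $\Omega$, and $(A\circ u_0)'$ has a unique, negative, nondegenerate global minimum. Decaying, step-like and periodic data are all allowed.

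Put $u_c=v(x_c,t_c)$ and $\lambda_c=\lambda_1(u_c)$. Scale $\sigma$ so that $\varphi_{\sigma t}(0,t_c)=-1$, and set
$$r=-\hat v_\sigma(0,t_c),\qquad\kappa=\varphi_{\sigma\sigma\sigma}(0,t_c).$$
The identities $\varphi_\sigma\hat v_t+(A-\lambda_1)\hat v_\sigma=0$ and $\varphi_{\sigma t}=\nabla\lambda_1\cdot\hat v_\sigma$ give $A(u_c)r=\lambda_cr$ and $\nabla\lambda_1(u_c)\cdot r=1$. Let $\ell$ be the corresponding left eigenvector with $\ell r=1$. Define
$$b=\ell B(u_c)r,\qquad\alpha=\Big(\frac{12\,b\,\epsilon^2}{\kappa^2}\Big)^{1/7},$$
using the real root. As in [Du], we assume $b\ne0$.

A *Hamiltonian perturbation* is a system
$$u_t+\eta\,\partial_x\frac{\delta H}{\delta u}=0,\qquad H=\int h(u,\epsilon u_x,\epsilon^2u_{xx},\dots)\,dx.\tag{3}$$
Here $\eta$ is a constant symmetric invertible matrix, and $h$ is polynomial in the derivatives, with smooth coefficients and no terms of degree one. For $n=1$ such terms are total derivatives anyway. System (3) has the form (2).

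Let $\hat L(u,\xi)$ be the Hermitian matrix by which the linearization of $\delta H/\delta u$ at a constant state $u$ acts on $e^{i\xi x/\epsilon}$. We make two assumptions on $\Omega$, which may be any neighbourhood of the closure of the range of $v$.

* **(H1) Nondegenerate dispersion.** There are integers $m_i\ge0$ and $m\ge2$ with $m_i+m_j+1=m$ whenever $\eta_{ij}\neq0$. The density $h$ involves at most $m_i$ derivatives of $u_i$. At constant states, its Hessian in the $n$ variables $\epsilon^{m_i}\partial_x^{m_i}u_i$ is definite, with a fixed sign.
* **(H2) Linear stability of constant states.** For real $\xi$, the eigenvalues of $\eta\hat L(u,\xi)$ are real and distinct.

Some assumption of this kind is needed. Degenerate dispersion can make the Cauchy problem ill-posed [JO], and non-real eigenvalues give growth rates of order $1/\epsilon$.

### 1.3 Results

**Theorem 1.** *Let (3) satisfy (H1) and (H2), and let $v$ have a generic catastrophe with $b\ne0$. Fix $T_*>0$ and an integer $k\ge3m$. For all small $\epsilon$, the Cauchy problem has a unique solution*
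$$u\in u_0+C\big([0,t_c+T_*\epsilon^{4/7}];H^k\big).$$
*It satisfies*
$$u(x,t)=u_c+\alpha\,U\!\left(\frac{x-x_c-\lambda_c(t-t_c)}{\kappa\alpha^3},\frac{t-t_c}{\kappa\alpha^2}\right)r+O(\epsilon^{4/7})\tag{4}$$
*uniformly for $|t-t_c|\le T_*\epsilon^{4/7}$ and $|x-x_c-\lambda_c(t-t_c)|\le T_*\epsilon^{6/7}$. Moreover,*
$$\|u(t)-v(t)\|_{L^\infty}\le C\epsilon^2\,(t_c-t+\epsilon^{4/7})^{-3},\qquad0\le t\le t_c.\tag{5}$$

Formula (4) is the conjectured one, including the constants and the error term. It shows that the rate $\epsilon^{2/7}$ given by (5) at $t=t_c$ is sharp, because $U(\cdot,0)$ is smooth while $v(\cdot,t_c)$ has a cube-root singularity.

**Scalar equations.** For $n=1$, (H2) is automatic, and (H1) says that the coefficient of the highest derivative does not vanish. Theorem 1 thus covers $u_t+A(u)u_x+\epsilon^2u_{xxx}=0$ for every smooth $A$, and the Kawahara equation. It also covers Dubrovin's general family
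$$h=f(u)-\tfrac{\epsilon^2}{24}c(u)u_x^2+\epsilon^4\big(p(u)u_{xx}^2+s(u)u_x^4\big),\qquad c(u_c)\ne0,$$
if $p$ has no zeros in an interval $\Omega$ as above, or if $p\equiv0$ and $c$ has none.

**Schrödinger equations.** Consider $i\epsilon\psi_t+\frac{\epsilon^2}2\psi_{xx}=G'(|\psi|^2)\psi$ with $G''>0$, away from vacuum. In the variables $\rho=|\psi|^2$ and $w=\epsilon(\arg\psi)_x$ it has the form (3), with
$$\eta=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad h=\tfrac12\rho w^2+G(\rho)+\frac{\epsilon^2\rho_x^2}{8\rho}.$$
Here $(m_1,m_2)=(1,0)$, and the eigenvalues in (H2) are $w\pm(\rho G''+\xi^2/4)^{1/2}$. So (H1), (H2) and $b\neq0$ always hold.

The method also applies to lattices.

**Theorem 2.** *Consider the Fermi–Pasta–Ulam–Tsingou chain*
$$\dot\rho_j=p_{j+1}-p_j,\qquad\dot p_j=\Phi'(\rho_j)-\Phi'(\rho_{j-1}),$$
*with $\Phi$ smooth and $\Phi''>0$. Suppose that the solution $v=(\rho,p)$ of $\rho_t=p_x$, $p_t=\Phi'(\rho)_x$ has a generic catastrophe. Place $\rho_j$ at $x=\epsilon(j+\frac12)$ and $p_j$ at $x=\epsilon j$, and take the initial values from $v$. On a circle, let $\epsilon$ divide the length.*

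*Then for every $T_*$ and all small $\epsilon$, the solution at lattice time $t/\epsilon$ exists for $0\le t\le t_c+T_*\epsilon^{4/7}$. It satisfies (4) and (5) at these points, with $b=\lambda_c/24$.*

Both theorems rest on the following result, which needs neither well-posedness nor Hamiltonian structure.

**Theorem 3.** *Consider any system (2) for which $v$ has a generic catastrophe, $b\ne0$ and $\ell\tilde B(u_c)r=0$. For all $T_*$ and $N$ and all small $\epsilon$, there is a smooth function on $\mathbb X\times[0,t_c+T_*\epsilon^{4/7}]$ that equals $u_0$ at $t=0$, satisfies (4) and (5), and solves (2) up to $O(\epsilon^N)$ in $L^\infty_tH^N_x$.*

The condition on $\tilde B$ holds for every system (3). Indeed, $\eta\hat L=A+(i\xi)^2B+(i\xi)^3\tilde B+\cdots$ with $\hat L$ Hermitian. Hence $\eta^{-1}\tilde B$ is antisymmetric, and $\ell$ is a multiple of $r^{\mathsf T}\eta^{-1}$.

Two related conjectures are not addressed here: the uniqueness of the real pole-free solution of (1), and the elliptic (focusing) case of [DGKM].

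### 1.4 Idea of the proof

We glue $U$ to $v$ and correct the result iteratively. The breaking characteristics compress at rate at most $(t_c-t)^{-1}$, with constant one, up to integrable errors. The resulting amplification is weaker than the growth of the dispersive source, so the linearized problem can be solved without losing any power of $\epsilon$. For systems, weights in the spirit of Goodman [Go] preserve this gain.

This produces approximate solutions of arbitrary accuracy. A cruder energy estimate, which loses a fixed power of $\epsilon$, then gives the true solution.

## 2. The inner and outer profiles

Let $V_*(X,T)$ be the real root of $X=TV_*-V_*^3/6$, wherever it is unique. We use three known facts.

* **(F1)** $U$ is real and smooth on $\mathbb R^2$. It solves (1) and $U_T+UU_X+\frac1{12}U_{XXX}=0$ [CV, Cl].
* **(F2)** $U=V_*+O(|T|^{-1})$ as $T\to-\infty$, uniformly in $X$ [Cl, Theorem 1.1].
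* **(F3)** $U=V_*+O(|X|^{-2})$ as $|X|\to\infty$, uniformly for $T$ bounded above [DL, Theorem 1].

We first upgrade them to bounds on all derivatives.

**Lemma 4.** *Let $\varrho=|T|^{1/2}+|X|^{1/3}$ and fix $T_1$. For $T\le T_1$ and $\varrho$ large,*
$$|\partial_T^k\partial_X^j(U-V_*)|\le C_{jk}\,\varrho^{-6-2k-3j}.$$

*Proof.* Put $\hbar=\varrho^{-7/2}$, $\bar X=X/\varrho^3$, $\bar T=T/\varrho^2$ and $\bar V=V_*(\bar X,\bar T)$. The point $(\bar X,\bar T)$ stays in a compact set avoiding the origin, and $\bar T\le o(1)$. Hence $\bar V^2/12-\bar T\ge c>0$. The function $y(\xi)=\varrho^{-1}U(X+\varrho^{-1/2}\xi,T)$ solves
$$\tfrac1{240}y''''+\tfrac1{24}(y'^2+2yy'')+\tfrac16y^3-\bar Ty+\bar X+\hbar\xi=0.\tag{6}$$
By (F2) and (F3), $y-\bar V\to0$ uniformly on $|\xi|\le2\hbar^{-1/2}$ as $\varrho\to\infty$.

On any unit subinterval, let $M_j=\sup\operatorname{dist}^j|y^{(j)}|$, where dist is the distance to the endpoints. Equation (6) gives $M_4\le C(1+M_1^2+M_2)$. Interior interpolation gives $M_j\le C(M_0+M_0^{1-j/4}M_4^{j/4})$. So $M_4\le C$. Interpolating again, $y',y'',y'''\to0$ uniformly on $|\xi|\le\hbar^{-1/2}$.

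Since $V_*^2/2-\bar T$ stays positive, we can recursively find smooth functions $V_i$, with $V_0=V_*$, such that
$$y_N=\sum_{i=0}^N\hbar^{2i}V_i(\bar X+\hbar\xi,\bar T)$$
solves (6) up to $O(\hbar^{2N+2})$, together with all derivatives. Let $\mathbf z$ be the vector formed by $y-y_N$ and its first three derivatives. On $|\xi|\le\hbar^{-1/2}$,
$$\mathbf z'=(\mathbf M+o(1))\mathbf z+O(\hbar^{2N+2}),$$
where $\mathbf M$ is the companion matrix of $\lambda^4/240+\bar V\lambda^2/12+\bar V^2/2-\bar T$. At $\lambda=i\omega$, with $\omega$ real, this polynomial equals
$$\tfrac1{240}(\omega^2-10\bar V)^2+\tfrac1{12}\bar V^2-\bar T\ge c.$$
Thus $\partial_\xi-\mathbf M$ has a Green kernel bounded uniformly by $C\exp(-2c_1|\xi|)$, for some $c_1>0$.

Cut off $\mathbf z$ within distance one of $\pm\hbar^{-1/2}$, apply this kernel, and absorb the $o(1)$ term in the norm $\sup\exp(-c_1|\xi|)|\cdot|$. This gives
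$$|\mathbf z(0)|\le C\hbar^{2N+2}+C\exp(-c_1\hbar^{-1/2}).$$
By the equation, every derivative of $y-y_N$ at $0$ is then $O(\hbar^{2N+2})$. Taking $2N\ge j$ yields $(y-y_0)^{(j)}(0)=O(\hbar^{j+2})$, which is the claim for $k=0$. The general case follows by induction from
$$(U-V_*)_T=-\tfrac12(U^2-V_*^2)_X-\tfrac1{12}U_{XXX}.\qquad\square$$

**Normalization.** Until the end of Section 4, replace $x,t,u,A$ by $x-x_c-\lambda_c(t-t_c)$, $t-t_c$, $u-u_c$, $A-\lambda_c$. The catastrophe is then at the origin, and $\lambda_1(0)=0$. We take $r_1(0)=r$. Define
$$q=\alpha U\Big(\frac x{\kappa\alpha^3},\frac t{\kappa\alpha^2}\Big),\qquad V=\alpha V_*\Big(\frac x{\kappa\alpha^3},\frac t{\kappa\alpha^2}\Big).$$
Then
$$q_t+qq_x+b\epsilon^2q_{xxx}=0,\qquad V_t+VV_x=0,\qquad x=tV-\kappa V^3/6.\tag{7}$$

**Lemma 5.** *Let $f=v-Vr$. Near the origin, for $t<0$,*
$$|\partial_t^k\partial_x^jf|\le C_{jk}\big(|t|^{1/2}+|x|^{1/3}\big)^{2-2k-3j}.$$

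*Proof.* By Taylor's formula, $\varrho^{-3}\varphi(\varrho\sigma,\varrho^2t)$ and $\varrho^{-1}\hat v(\varrho\sigma,\varrho^2t)$ are smooth in $(\varrho,\sigma,t)$ up to $\varrho=0$. There they equal $-t\sigma+\kappa\sigma^3/6$ and $-\sigma r$.

On the compact set $\{t\le0,\ \frac12\le|t|^{1/2}+|x|^{1/3}\le2\}$, the equation $x=-t\sigma+\kappa\sigma^3/6$ has the simple root $\sigma=-V$. The implicit function theorem gives $\varrho^{-1}v(\varrho^3x,\varrho^2t)=Vr+O(\varrho)$ on this set, in every $C^k$. Rescaling proves the claim. $\square$

## 3. The first approximation

### 3.1 Weights

Put $\delta=\epsilon^{2/7}$, $\nu=\delta^{1/2}$ and $I=[-t_c,T_*\delta^2]$. Fix a smooth nondecreasing function $\tau_1$ with $\tau_1(T)=T$ for $T\le-2$ and $\tau_1(T)=-1$ for $T\ge0$. Define
$$\tau(t)=\delta^2\tau_1(t/\delta^2),\qquad s=(-\tau)^{1/2},\qquad d=s+|x|^{1/3},\qquad\mu=\epsilon^2s^{-7}.$$
On $I$ we have $s^2\asymp|t|+\delta^2$ and
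$$\delta\le s\le C,\qquad\mu\le1,\qquad\epsilon s^{-3}\le\nu,\qquad s\mu\le\nu^2.\tag{8}$$
For $t\le-2\delta^2$ we have $s^2=|t|$. For $t\ge-2\delta^2$ we have $s\asymp\delta$ and $\mu\asymp1$. It follows that
$$e(t):=s^{-1}+(\mu+\nu)s^{-2}\qquad\text{satisfies}\qquad\int_Ie\,dt\le C.\tag{9}$$

For a weight $\omega(t)$, write $F=\mathcal O(\omega)$ if every space-time derivative $\partial^j$, of any order $j\geq 0$, satisfies
$$\|\partial^jF(t)\|_{L^2}\le C_j\,\omega\,s^{3/2-3j},\qquad t\in I,$$
uniformly in $\epsilon$. By Sobolev's inequality this implies $\|\partial^jF\|_{L^\infty}\le C_j\omega s^{-3j}$. We write the latter property as $F=\mathcal O_\infty(\omega)$. Leibniz's rule gives $\mathcal O_\infty(\omega)\mathcal O(\omega')=\mathcal O(\omega\omega')$.

In a fixed small neighbourhood of the origin, and for $\omega=\omega(x,t)$, write $F\in S(\omega)$ if
$$|\partial_t^k\partial_x^jF|\le C_{jk}\,\omega\,s^{-2k}d^{-3j}\qquad\text{for all }j,k.$$
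Since $\|d^{-2}\|_{L^2}\le Cs^{-1/2}$, a function in $S(\omega(t)s^2d^{-2})$ obeys the $\mathcal O(\omega)$ bounds in that neighbourhood.

### 3.2 Construction

**Proposition 6.** *Under the hypotheses of Theorem 3, there is a smooth function $a$ on $\mathbb X\times I$, with values in a fixed compact subset of $\Omega$ and with $a(-t_c)=u_0$, such that:*

1. *$a$ satisfies (4) and (5);*
2. *$a_x,a_t=\mathcal O(s^{-2})$ and $\mathcal R(a)=\mathcal O(\mu)$;*
3. *for some function $\theta(x,t)$,*
$$0\le\theta\le s^{-2},\qquad|a_x+\theta r|+|a_t|+|a|\theta\le Ce(t).\tag{10}$$

*Proof.* Let $A_0=A(0)$ and $\mathbf c=A'(0)[r]r$, where $A'(u)[w]$ denotes the directional derivative. Then $\ell\mathbf c=\nabla\lambda_1\cdot r=1$. The range of $A_0$ is $\ker\ell$, so we can choose vectors $\mathbf y_i$ with
$$2A_0\mathbf y_1=r-\mathbf c,\qquad A_0\mathbf y_2=br-B(0)r,\qquad A_0\mathbf y_3=-\tilde B(0)r.$$

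We continue functions past the breaking time by a Taylor polynomial. Write $F^\tau(x,t)=F(x,\tau(t))$ and
$$EF=F^\tau+(t-\tau)(F_t)^\tau.$$
Let $\chi(x,t)$ be a fixed cutoff with small support, equal to one near the origin. Define
$$Z=q-EV,\qquad Y=\big(q^2-E(V^2)\big)\mathbf y_1+\epsilon^2q_{xx}\mathbf y_2+\epsilon^3q_{xxx}\mathbf y_3,$$
$$a=Ev+\chi\,(Zr+Y).$$

*Sizes of the terms.* Put $\omega=\mu s^2d^{-2}\le1$. We claim that
$$t-\tau\in S(\mu s^2),\qquad q\in S(d),\qquad Z\in S(s^2\omega/d),\qquad Y\in S(s^2\omega).\tag{11}$$
The first statement is immediate. Let $C_0$ be large. Where $d\le C_0\delta$, the others follow by scaling, since $(x/\delta^3,t/\delta^2)$ lies in a compact set.

Where $d\ge C_0\delta$, Lemma 4 gives $q-V\in S(\delta^7d^{-6})$ and $q^2-V^2\in S(\delta^7d^{-5})$. The differences $V-EV$ and $V^2-E(V^2)$ vanish for $t\le-2\delta^2$. At later times Taylor's formula puts them in $S(\delta^4d^{-3})$ and $S(\delta^4d^{-2})$. Finally, $\epsilon^2q_{xx}$ and $\epsilon^3q_{xxx}$ lie in $S(\delta^7d^{-5})$. This proves (11).

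*The residual where $\chi=1$.* Here $a=qr+F$, with $F=Ef+Y\in S(d^2)$. Define
$$Q(q,F)=\big(A(qr+F)-A_0\big)(qr+F)_x-qq_x\mathbf c.$$
By Taylor's formula, $Q$ is a sum of terms of the types $qF_x$, $FF_x$, $Fq_x$ and $q^2q_x$, with coefficients smooth in $(q,F)$.

Put $g=f-V^2\mathbf y_1$. By (7), the equation for $v$ reads
$$f_t+A_0g_x+Q(V,f)=0.\tag{12}$$
We also have $F=Eg+q^2\mathbf y_1+\epsilon^2q_{xx}\mathbf y_2+\epsilon^3q_{xxx}\mathbf y_3$. So (7) and the choice of the $\mathbf y_i$ give
$$\mathcal R(a)=F_t+A_0Eg_x+Q(q,F)+\mathcal P_1,$$
where
$$\mathcal P_1=\mathcal P(a)-\epsilon^2q_{xxx}B(0)r-\epsilon^3q_{xxxx}\tilde B(0)r.$$
Now use $(Ef)_t=(f_t)^\tau+(t-\tau)\tau'(f_{tt})^\tau$ and subtract (12) evaluated at time $\tau$:
$$\mathcal R(a)=Y_t+(t-\tau)\big[\tau'(f_{tt})^\tau+(A_0g_{xt})^\tau\big]+\big[Q(q,F)-Q(V^\tau,f^\tau)\big]+\mathcal P_1.$$
Each of the four terms lies in $S(\omega)$.

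* For $Y_t$ this follows from (11).
* Lemma 5 and the time derivative of (12) show that $(f_{tt})^\tau$ and $(A_0g_{xt})^\tau$ lie in $S(d^{-2})$. This handles the second term.
* By (11), $q-V^\tau\in S(\omega d)$ and $F-f^\tau\in S(\omega d^2)$. The form of $Q$ then handles the third term.
* Since $a\in S(d)$, a monomial of $\epsilon^kP_k(a)$ with $p$ differentiated factors lies in $S\big(\epsilon^2d^{p-9}(\epsilon d^{-3})^{k-2}\big)$. We have $(\epsilon d^{-3})^2\le d$. So the monomial lies in $S(\epsilon^2d^{-7})\subset S(\omega)$ unless $p=1$ and $k\in\{2,3\}$. In those two cases, the subtraction in $\mathcal P_1$ gains the required factor $d$.

*The residual away from the origin.* Here the derivatives of $v$ are bounded in $L^2\cap L^\infty$, and $d\asymp1$ on the support of $\chi$. By (11), the $\partial_t^k\partial_x^j$ derivatives of $a-v^\tau$ and of $a_t-(v_t)^\tau$ are $O(\mu s^{2-2k})$ in $L^2\cap L^\infty$. The same holds for $\mathcal P(a)$, because $\epsilon^2=\mu s^7$. Subtracting the equation for $v$ at time $\tau$ gives the same bound for $\mathcal R(a)$. Altogether, $\mathcal R(a)=\mathcal O(\mu)$.

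*The remaining assertions.* Where $\chi=1$ we have $a_x\in S(d^{-2})$ and $F_t\in S(1)$, and (7) gives $q_t\in S(d^{-1})$. With the bounds away from the origin, this completes assertion 2 and shows $|a_t|\le Cs^{-1}$.

Formula (4) for $a$ follows from $F\in S(d^2)$. By (11), $a-v^\tau=O(s\mu)=O(\delta)$, so $a$ stays in a compact subset of $\Omega$. Since $|v_t|\le C|t|^{-1/2}$, we also have $v-v^\tau=O(s\mu)$ for $t\le0$. As $s\mu=\epsilon^2s^{-6}$, this gives (5).

Finally, set $\theta=-V_x=(|t|+\kappa V^2/2)^{-1}$ where $\chi=1$ and $t\le-2\delta^2$, and set $\theta=0$ elsewhere. In the first region,
$$a_x+\theta r=Z_xr+F_x=O(\mu s^{-2}+s^{-1}),\qquad|a|\theta\le Cd^{-1}.$$
Elsewhere, either $a_x$ is bounded or $\mu\asymp1$. This proves (10). $\square$

## 4. Approximations of every order

Any smooth function of $a$ is $\mathcal O_\infty(1)$, and its first derivatives are $\mathcal O_\infty(s^{-2})$. Define
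$$\mathcal Lw=w_t+A(a)w_x+A'(a)[w]a_x+\epsilon^2B(a)w_{xxx}.$$
The following estimate is the core of the proof.

**Proposition 7.** *For every $F=\mathcal O(\mu)$ there is $w=\mathcal O(s^2\mu)$ with $w(-t_c)=0$ and $\mathcal Lw=F+\mathcal O(\nu\mu)$.*

*Proof.* **Step 1: diagonalization.** Let $R$ be the matrix with columns $r_i(a)$, and let $\ell_i$ be the rows of $R^{-1}$. Put $\mathsf A=\operatorname{diag}(\lambda_i(a))$ and $\mathsf B=R^{-1}B(a)R$. For $y=\mathcal O(s^2\mu)$,
$$R^{-1}\mathcal L(Ry)=y_t+\mathsf Ay_x+My+\epsilon^2\mathsf By_{xxx}+\mathcal O(\nu\mu),\tag{13}$$
where
$$My=R^{-1}\big((R_t+A(a)R_x)y+A'(a)[Ry]a_x\big).$$
Indeed, the dispersive terms in which a derivative falls on $R$ are $\mathcal O(\epsilon^2s^{-6}\mu)$.

We have $M=\mathcal O_\infty(s^{-2})$ and
$$M_{11}=\ell_1(\partial_t+\lambda_1\partial_x)r_1+\ell_1A'(a)[r_1]a_x.$$
By (10), $|a||a_x|\le Ce$. So in any coefficient multiplying $a_x$ we may set $a=0$, at the cost of $O(e)$. Since $\lambda_1(0)=0$ and $\ell\mathbf c=\nabla\lambda_1\cdot r=1$, we obtain
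$$M_{11}=-\theta+O(e),\qquad\partial_x\lambda_1(a)=-\theta+O(e),\qquad|M|+|\mathsf A_x|\le C(\theta+e).\tag{14}$$

**Step 2: a model problem.** Let $\mathsf b=\operatorname{diag}(\mathsf b_i)$ be the diagonal part of $\mathsf B$. Put $\Xi=\delta^{-13/4}$, so that
$$\epsilon^2\Xi^2=\nu,\qquad(s^3\Xi)^{-2}\le\nu.\tag{15}$$
Let $J=\psi(-i\partial_x/\Xi)$, where $\psi\in C_c^\infty$ is real, even and equal to one near zero. Solve
$$z_t+\mathsf Az_x+Mz+\epsilon^2J\mathsf bJz_{xxx}=R^{-1}F,\qquad z(-t_c)=0.\tag{16}$$
This is a diagonal hyperbolic system plus an operator that is bounded on every $H^j$, so it has a smooth solution on $I$. We claim that $z=\mathcal O(s^2\mu)$.

Fix $j$ and put $\zeta=\partial_x^jz$. For a large constant $K=K_j$, define
$$p_i=\exp\big(K\lambda_i(0)\,\ell a\big),\qquad n_j^2=\sum_i\int p_i\zeta_i^2\,dx\asymp\|\zeta\|_{L^2}^2.$$
By (10),
$$(p_i-1)\theta=O(e),\qquad(\partial_t+\lambda_i\partial_x)p_i=-K\lambda_i(0)^2\theta+O(e).$$
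Differentiate (16) $j$ times. The non-dispersive terms of $\frac d{dt}n_j^2$ that are quadratic in $\zeta$ have the integrand
$$\sum_i\big[(\partial_t+\lambda_i\partial_x)p_i+(1-2j)p_i\,\partial_x\lambda_i\big]\zeta_i^2-2\sum_ip_i\zeta_i(M\zeta)_i.$$
Write $\zeta'=(\zeta_2,\dots,\zeta_n)$. By (14), this integrand is at most
$$\theta\Big[(2j+1)\zeta_1^2+C_j|\zeta||\zeta'|-K\sum_{i\ge2}\lambda_i(0)^2\zeta_i^2\Big]+C_{j,K}\,e|\zeta|^2,$$
where $C_j$ does not depend on $K$. Since $\lambda_i(0)\ne0$ for $i\ge2$, we can choose $K$ so that the bracket is at most $(2j+2)\zeta_1^2$. Recall that $p_1=1$ and $\theta\le s^{-2}$.

For the dispersive term we use two elementary facts:
$$\|[J,p_i]\|_{L^2\to L^2}\le C\Xi^{-1}s^{-2},\qquad\int\gamma\,y\,y_{xxx}=\tfrac32\int\gamma_xy_x^2-\tfrac12\int\gamma_{xxx}y^2.$$
With $\gamma=p_i\mathsf b_i$ and $y=J\zeta_i$, they give
$$\epsilon^2\big|\langle J\mathsf b_iJ\partial_x^3\zeta_i,\,p_i\zeta_i\rangle\big|\le C\epsilon^2(\Xi^2s^{-2}+s^{-8})n_j^2\le C\nu s^{-2}n_j^2.$$

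It remains to treat the other Leibniz terms. If $l\ge1$ derivatives fall on $\mathsf b$, the term has norm at most $C\nu s^{1-3l}n_{j-l+1}$. If $l\ge2$ fall on $\mathsf A$, the norm is at most $Cs^{1-3l}n_{j-l+1}$. If $l\ge1$ fall on $M$, it is at most $Cs^{-2-3l}n_{j-l}$. Therefore
$$\frac{dn_j}{dt}\le\big((j+1)s^{-2}+Ce\big)n_j+C\sum_{l<j}s^{-2-3(j-l)}n_l+C\epsilon^2s^{-11/2-3j}.\tag{17}$$

We prove $n_j\le C\epsilon^2s^{-7/2-3j}$ by induction on $j$. By the induction hypothesis, the sum in (17) is bounded by a multiple of the last term. By (9), the integrating factor from $t'$ to $t$ is at most $C(s(t')/s(t))^{2j+2}$. Hence
$$n_j(t)\le C\epsilon^2s(t)^{-2j-2}\int_{-t_c}^ts(t')^{-7/2-j}\,dt'\le C\epsilon^2s(t)^{-7/2-3j}.$$
The last step uses $\int_{-t_c}^t s^{-p}\,dt'\le Cs(t)^{2-p}$ for $p>2$. These are the $\mathcal O(s^2\mu)$ bounds for $x$-derivatives. The bounds for time derivatives follow inductively from (16).

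**Step 3: the off-diagonal dispersion.** By (15), $1-J$ maps $\mathcal O(\omega)$ to $\mathcal O(\nu\omega)$. So (16) gives
$$z_t+\mathsf Az_x+Mz+\epsilon^2\mathsf bz_{xxx}=R^{-1}F+\mathcal O(\nu\mu).$$
In particular, $z_t+\mathsf Az_x=\mathcal O(\mu)$.

Set $\Gamma_{ii}=0$ and $\Gamma_{ij}=-\mathsf B_{ij}/(\lambda_i-\lambda_j)$ for $i\ne j$. Then $[\mathsf A,\Gamma]=\mathsf b-\mathsf B$. The function $\tilde z=\epsilon^2\Gamma z_{xx}$ is $\mathcal O(\nu^2s^2\mu)$, and
$$\tilde z_t+\mathsf A\tilde z_x=\epsilon^2[\mathsf A,\Gamma]z_{xxx}+\epsilon^2\Gamma\,\partial_x^2(z_t+\mathsf Az_x)+\mathcal O(\nu^2\mu).$$
The second term on the right is $\mathcal O(\nu^2\mu)$, and so is $M\tilde z+\epsilon^2\mathsf B\tilde z_{xxx}$. By (13), $w=R(z+\tilde z)$ has the required properties. $\square$

**Proof of Theorem 3.** We first claim that, whenever $w$ and $\bar a-a$ are $\mathcal O(s^2\mu)$,
$$\mathcal R'(\bar a)w=\mathcal Lw+\mathcal O(\nu\mu).\tag{18}$$
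Note that $\bar a-a=O(\delta^2)$ and $\bar a_x=\mathcal O(s^{-2})$. Replacing $\bar a$ by $a$ in the hyperbolic terms costs $\mathcal O(s\mu^2)$.

The linearization of a monomial of $\epsilon^kP_k$ with $p$ differentiated factors is
$$\mathcal O\big(\mu^2s^{p-1}(\epsilon s^{-3})^{k-2}\big).$$
By (8), this is $\mathcal O(\nu\mu)$ unless $(k,p)=(2,1)$. The remaining term contributes $\epsilon^2B(a)w_{xxx}+\mathcal O(s\mu^2)$. Since $s\mu\le\nu^2$, this proves (18).

Now set $a_0=a$ and suppose that
$$a_i(-t_c)=u_0,\qquad a_i-a=\mathcal O(s^2\mu),\qquad\mathcal R(a_i)=\mathcal O(\nu^i\mu).\tag{19}$$
Apply Proposition 7 with $F=-\nu^{-i}\mathcal R(a_i)$, and put $a_{i+1}=a_i+\nu^iw$. By (18),
$$\mathcal R(a_{i+1})=\mathcal R(a_i)+\nu^i\int_0^1\mathcal R'(a_i+\vartheta\nu^iw)\,w\,d\vartheta=\mathcal O(\nu^{i+1}\mu).$$
Thus (19) holds for every $i$. Since $s^2\mu\le\delta^2$ and $s^2\mu\le Cs\mu$, each $a_i$ inherits (4) and (5) from $a$. Taking $i$ large proves the theorem. $\square$

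## 5. Proof of Theorem 1

### 5.1 Fast variables

Return to the original frame. The classes $\mathcal O(\omega)$ are unchanged, since they treat $x$- and $t$-derivatives alike. Pass to the variables $y=x/\epsilon$ and $\varsigma=t/\epsilon$, and write a dot for $\partial_\varsigma$. The function $\Lambda=\epsilon s^{-2}$ satisfies
$$c\epsilon\le\Lambda\le\delta^{3/2},\qquad\int\Lambda\,d\varsigma\le C\log(1/\epsilon).\tag{20}$$

Let $\bar a=a_{7N}$ be given by (19), and let $\mathrm{Res}=\epsilon\mathcal R(\bar a)$ be its residual in the new variables. For derivatives in $(y,\varsigma)$ up to any fixed order, and for $\epsilon\le\epsilon_0(N)$,
$$\|\partial^j\bar a\|_{L^\infty}\le C_j\Lambda\quad(j\ge1),\qquad\|\partial^j\mathrm{Res}\|_{L^2_y}\le\epsilon^N\quad(j\ge0).\tag{21}$$
The constants $C_j$ **do not depend on $N$**. Indeed, $\bar a-a$ contributes at most $C_{j,N}\,s\mu\Lambda$ to the first bound, and $s\mu\le\delta$. All constants below are likewise independent of $N$. Note also that $\bar a-u_0\in H^\infty$ at each time, by the bounds on $\partial_t\bar a$.

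Replacing $(\eta,h)$ by $(-\eta,-h)$ if necessary, assume that the Hessian in (H1) is positive. Let $\mathsf Du=(\partial_y^lu_i)_{l\le m_i}$, and let $\mathsf D^*$ be the formal adjoint of $\mathsf D$. Equation (3) becomes
$$\dot u+\eta\,\partial_y\mathsf D^*h'(\mathsf Du)=0.$$
We use the norms $\|z\|_l=\|\mathsf Dz\|_{H^l}$.

The matrix $\eta$ maps the coordinates with $m_j=p$ bijectively onto those with $m_i=m-1-p$. Hence $(\eta^{-1})_{ij}\ne0$ also implies $m_i+m_j+1=m$.

### 5.2 A modified energy

By (H1), $\hat L\ge c\operatorname{diag}(\langle\xi\rangle^{2m_i})$ for $|\xi|\ge\xi_0$, uniformly on compact subsets of $\Omega$. We repair the low frequencies using (H2).

Let $\pi_j(u,\xi)$ be the spectral projections of $\eta\hat L$, and put $\hat S=\sum_j\pi_j^*\pi_j$. Then $\hat S$ is smooth and positive, and $\hat S\eta\hat L$ is Hermitian. Choose an even $\Theta\in C_c^\infty$ with $0\le\Theta\le1$ and $\Theta=1$ on $[-\xi_0,\xi_0]$. Let $\Sigma$ be the self-adjoint part of
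$$\Theta(-i\partial_y)\operatorname{Op}\big[(\hat S-\hat L)(\bar a(y),\xi)\,\Theta(\xi)\big],$$
where Op is the standard quantization. The operator $\Sigma$ preserves real functions. It acts only on frequencies in the support of $\Theta$ and produces only such frequencies.

Write $h''(\bar a,0)$ for the Hessian of $h$ with all derivative variables set to zero.

**Lemma 8.** *Let $L=\mathsf D^*\mathsf h\mathsf D$, where $\mathsf h$ is a symmetric matrix function with $\|\mathsf h-h''(\bar a,0)\|_{L^\infty}\le C\Lambda$. For small $\epsilon$ and real $z$,*
$$\langle(L+\Sigma)z,z\rangle\asymp\|z\|_0^2,\qquad|\langle\dot\Sigma z,z\rangle|+|\langle\Sigma z,\eta\partial_yLz\rangle|\le C\Lambda\|z\|_0^2.$$

*Proof.* Since $\Sigma$ is smoothing, replacing $\mathsf h$ by $h''(\bar a,0)$ costs $O(\Lambda)\|z\|_0^2$ in each expression. The bound for $\dot\Sigma$ follows from (21).

A symbol with compact support in $\xi$ has a kernel of the form $\mathsf k(\bar a(y),y-y')$, which is Schwartz in $y-y'$. On a circle we let this kernel act on periodic functions. The derivatives of $\bar a$ are $O(\Lambda)$, and $|\bar a(y)-\bar a(y')|\le C\Lambda|y-y'|$. By Schur's test, adjoints and products of such operators therefore correspond to adjoints and products of their symbols, up to $O(\Lambda)$ in operator norm. The same is true of their products with $\eta\partial_yL$.

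In this sense $\Sigma\eta\partial_yL$ has the symbol $i\xi\,\Theta^2(\hat S-\hat L)\eta\hat L$. This symbol is skew-Hermitian, which proves the second estimate.

The symbol of $L+\Sigma$ is
$$\Theta^2\hat S+(1-\Theta^2)\hat L\asymp\operatorname{diag}(\langle\xi\rangle^{2m_i}).$$
For constant $\bar a$, the first estimate is therefore Plancherel's theorem. In general, take a partition $\sum\phi_j^2=1$ at scale $\Lambda^{-1/2}$ and apply the constant case to each $\phi_jz$. Localizing, and freezing $\bar a$ on each support, costs $O(\Lambda^{1/2})\|z\|_0^2$ in total. This error is absorbed for small $\epsilon$. $\square$

### 5.3 Existence and stability

We estimate time derivatives and recover space derivatives by ellipticity, as in [DH]. Let $\Pi$ be the Fourier projection onto a large symmetric interval containing the support of $\Theta$. In $\Pi L^2$, solve the ordinary differential equation
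$$\dot w+\Pi\eta\partial_y\mathsf D^*\big[h'(\mathsf D\bar a+\mathsf Dw)-h'(\mathsf D\bar a)\big]=-\Pi\,\mathrm{Res},\qquad w(0)=0.$$
Put
$$w_j=\partial_\varsigma^jw,\qquad L=\mathsf D^*h''(\mathsf D\bar a+\mathsf Dw)\mathsf D,\qquad\mathcal N=\sum_{j=0}^k\|w_j\|_{m(k-j)}.$$
The equation and (21) give $\mathcal N(0)\le C\epsilon^N$. We work on the time interval where $\mathcal N\le\epsilon$. There $\mathcal N\le C\Lambda$, so Lemma 8 applies. All estimates will be uniform in $\Pi$.

*The differentiated equation.* For $0\le j\le k$,
$$w_{j+1}+\Pi\eta\partial_yLw_j=\Pi G_j,\qquad G_j=-\eta\partial_y\mathsf D^*\mathsf K_j-\partial_\varsigma^j\mathrm{Res}.\tag{22}$$
Here $\mathsf K_0$ is the quadratic Taylor remainder of $h'$. For $j\ge1$, the chain rule expresses $\mathsf K_j$ as a sum of products. Each product consists of a smooth function of $(\mathsf D\bar a,\mathsf Dw)$, a factor $\mathsf Dw_i$ with $i<j$, and at least one further factor. Each further factor is either another such $\mathsf Dw_i$ or a time derivative of $\mathsf D\bar a$.

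The spaces $H^l$, $l\ge1$, are algebras. So $\mathsf K_0$ is $O(\Lambda\mathcal N)$ in $H^{mk}$, and $\mathsf K_j$ is $O(\Lambda\mathcal N)$ in $H^{m(k-j+1)}$ for $j\ge1$. By (H1), $\|\eta\partial_y\mathsf D^*\mathsf K\|_l\le C\|\mathsf K\|_{H^{l+m}}$. Consequently
$$\|G_j\|_l\le C(\Lambda\mathcal N+\epsilon^N)\qquad\text{for }l=m\max(k-j-1,0).\tag{23}$$

*The elliptic estimate.* Let $j<k$ and $l=m(k-j)$. Apply $\eta^{-1}\partial_y^{l-1}$ to (22) and pair with $\partial_y^lw_j=\Pi\partial_y^lw_j$. The zero pattern of $\eta^{-1}$ gives
$$|\langle\partial_y^lLw_j,\partial_y^lw_j\rangle|\le C\big(\|w_{j+1}\|_{l-m}+\|G_j\|_{l-m}\big)\|w_j\|_l.$$
Commuting $\partial_y^l$ through $L$ costs $C\Lambda\|w_j\|_l^2$. Also, $|\langle\Sigma\partial_y^lw_j,\partial_y^lw_j\rangle|\le C\|w_j\|_0^2$. Lemma 8 therefore yields
$$\|w_j\|_l\le C\big(\|w_j\|_0+\|w_{j+1}\|_{l-m}+\Lambda\mathcal N+\epsilon^N\big).$$
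Induct downward on $j$ and absorb the term $\Lambda\mathcal N$. The result is
$$\mathcal N^2\le C\mathcal E,\qquad\mathcal E:=\epsilon^{2N-2}+\sum_{j=0}^k\langle(L+\Sigma)w_j,w_j\rangle.$$

*The energy estimate.* The operator $\Pi\eta\partial_y$ is skew-adjoint, so $\langle Lw_j,\Pi\eta\partial_yLw_j\rangle=0$. The coefficients of $\dot L$ are $O(\Lambda)$, and $\Pi\Sigma=\Sigma$. Hence (22), (23) and Lemma 8 give
$$\dot{\mathcal E}\le C\Lambda\mathcal N^2+C\epsilon^N\mathcal N\le C\Lambda\mathcal E.$$
By Gronwall's inequality and (20),
$$\mathcal N\le C\epsilon^{N-C_1},$$
with $C_1$ independent of $N$. Choose $N\ge C_1+3$. Then $\mathcal N\le\epsilon^2$ for small $\epsilon$. This improves the assumption $\mathcal N\le\epsilon$, so $w$ exists and obeys this bound on the whole time interval.

*The limit.* Let $\Pi$ increase to the identity. A subsequence of the solutions converges weakly, and $\mathsf Dw$ converges locally uniformly. The limit gives a solution $u=\bar a+w$ of (3). Since $w$ is bounded in $\|\cdot\|_{mk}$ and Lipschitz in time in $\|\cdot\|_{m(k-1)}$, it is continuous in $H^k$. Finally, $\|w\|_{L^\infty}\le C\epsilon^2$, so $u$ inherits (4) and (5) from $\bar a$.

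*Uniqueness.* Let $u+z$ be another solution in the stated class. Then
$$\dot z+\eta\partial_y\mathsf D^*\mathsf h\mathsf Dz=0,\qquad\mathsf h=\int_0^1h''(\mathsf Du+\vartheta\mathsf Dz)\,d\vartheta.$$
The norm $\|z\|_{2m}$ is continuous in time because $k\ge3m$. As long as it is at most $\epsilon$, Lemma 8 applies and $\dot{\mathsf h}=O(\Lambda)$. The energy estimate with $j=0$ then forces $z=0$. By continuity, $z=0$ throughout. $\square$

## 6. Proof of Theorem 2

Put $\mathcal F(\rho,p)=-(p,\Phi'(\rho))$ and
$$\nabla_\epsilon g(x)=\frac{g(x+\epsilon/2)-g(x-\epsilon/2)}\epsilon\sim\sum_{l\ge0}\frac{(\epsilon/2)^{2l}}{(2l+1)!}\,\partial_x^{2l+1}g.$$
The chain is the restriction of $u_t+\nabla_\epsilon\mathcal F(u)=0$ to the staggered grid.

Truncating the series at $l=l_0\ge1$ gives a system (2) with $B=A/24$ and $\tilde B=0$. Thus $b=\lambda_c/24$, which is nonzero because $\lambda_c^2=\Phi''>0$. Construct $\bar a=a_{7N}$ for this system. The first approximation $a$ does not depend on $l_0$, so the constants in (21) depend on neither $N$ nor $l_0$.

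In fast variables, Plancherel's theorem bounds the truncation error in $H^1_y$ by
$$C\|\partial_y^{2l_0+3}\mathcal F(\bar a)\|_{H^1_y}\le C_{l_0,N}\,\epsilon^{-1/2}\nu^{2l_0+3}.$$
For $l_0$ large and $\epsilon$ small, this is at most $\epsilon^N$. Sampling on a unit grid is bounded from $H^1$ to $\ell^2$. So the samples $(\bar\rho_j,\bar p_j)$ of $\bar a$ solve the chain up to $O(\epsilon^N)$ in $\ell^2$, and they have the correct initial values.

The difference $(\tilde\rho,\tilde p)$ between the true solution and these samples solves an ordinary differential equation in $\ell^2$. Set
$$\mathcal E=\epsilon^{2N-2}+\sum_j\big(\tilde p_j^2+\Phi''(\bar\rho_j)\tilde\rho_j^2\big).$$
In $\dot{\mathcal E}$, the quadratic flux terms cancel on summation by parts. As long as $\mathcal E\le\epsilon^2$, this leaves
$$\dot{\mathcal E}\le C\big(\Lambda\mathcal E+\mathcal E^{3/2}+\epsilon^N\mathcal E^{1/2}\big)\le C\Lambda\mathcal E.$$
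By (20), $\mathcal E\le\epsilon^{2N-2-C_2}$ with $C_2$ independent of $N$. For $N$ large, the solution therefore exists on the whole interval and differs from the samples by $O(\epsilon^2)$. Since $\bar a$ satisfies (4) and (5), the theorem follows. $\square$
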